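\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\f}{\mathfrak f}
\newcommand{\n}{\mathfrak n}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Hopf surfaces, hyperbolic geometry and\\ threefolds with trivial canonical bundle}
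\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $S^3\times S^3$ carries infinitely many complex structures with trivial canonical bundle, and that every finitely presented group is the fundamental group of a compact complex threefold with trivial canonical bundle. Both results come from a surgery which exchanges an elliptic curve for a Hopf surface and preserves holomorphic volume forms. For the first we apply it to an affine quotient of $\C^3$, for the second to quotients of $\SL(2,\C)$. We also find a simply-connected 6-manifold on which the complex structures with trivial canonical bundle fall into infinitely many deformation classes. These are told apart by the volumes of hyperbolic 3-manifolds.
\end{abstract}

\tableofcontents

\section{Introduction}

This article is about the topology of compact complex threefolds with \emph{holomorphically trivial canonical bundle}. Fine and Panov \cite{FP} used hyperbolic knots to put infinitely many such structures on $2(S^3\times S^3)\#(S^2\times S^4)$. We go beyond their theorem in three directions.

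\begin{itemize}
\item The manifold $S^3\times S^3$ carries infinitely many pairwise non-biholomorphic complex structures with trivial canonical bundle (Theorem~\ref{S3S3}).
\item Every finitely presented group is the fundamental group of a compact complex threefold with trivial canonical bundle, which can be chosen with $b_2$ and $b_3$ arbitrarily large (Theorem~\ref{groups}). The same groups occur in all higher dimensions (Corollary~\ref{higher}).
\item On one closed simply-connected 6-manifold there are infinitely many such structures, no two of which can be deformed into each other through manifolds with trivial canonical bundle (Theorem~\ref{classes}).
\end{itemize}

To the best of our knowledge all three statements are new, and not even one structure as in the first was known. We first place them in context and then describe the constructions.

\subsection{Simply-connected examples}

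A holomorphic volume form $\Omega$ on a compact threefold is closed and has $\int\Omega\wedge\bar\Omega\neq0$. Hence $b_3\geq 2$, and $S^3\times S^3$ has the smallest homology that such a threefold can have.

The conifold transitions of Clemens, Friedman and Lu--Tian \cite{clemens,friedman,lu-tian} give holomorphic volume forms on the connected sum $k(S^3\times S^3)$ for every $k\geq2$. Theorem~\ref{S3S3} supplies the missing case, so that $k(S^3\times S^3)$ has a complex structure with trivial canonical bundle if and only if $k\geq1$. Complex structures on $S^3\times S^3$ itself go back to Calabi and Eckmann \cite{CE}, but theirs have no holomorphic 3-forms. The same is necessarily true of the recent complex structures on $S^6$ due to Alp\"oge and Claude \cite{AC} (see Engel \cite{engel}). In the opposite direction, simply-connected examples with trivial canonical bundle and large $b_2$ appear in \cite{FP} and in the work of Hashimoto--Sano \cite{HS}.

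\subsection{Fundamental groups}

Taubes \cite{taubes} realised every finitely presented group as the fundamental group of a compact complex threefold. His examples are twistor spaces, so they have no holomorphic volume form. In a sequel to \cite{FP}, Fine and Panov \cite{FP2} realised every such group by a \emph{symplectic} 6-manifold with $c_1=0$ and large $b_2$ and $b_3$. Theorem~\ref{groups} is the holomorphic counterpart of their result.

The groups previously known to occur in the holomorphic setting are rather special. They include certain solvable groups \cite{FOU}, lattices in $\SL(2,\C)$ \cite{ghys} and the groups of Fei's torus and K3 fibrations over curves \cite{fei}. Khelifati \cite{khelifati} has recently asked which non-amenable finitely presented groups occur. The answer is that they all do.

\subsection{Deformation classes}

At the end of \cite{FP} it is suggested that the threefolds built there lie in infinitely many connected components of the space of complex structures with trivial canonical bundle. Theorem~\ref{classes} shows that this phenomenon does occur. It concerns a different 6-manifold, however, and we do not settle the suggestion as originally made; see \S\ref{concluding}. A related kind of unboundedness, that of the dimension of the Kuranishi space, has been found on $S^6$ by Viaclovsky \cite{viaclovsky}.

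\subsection{Outline of the constructions}

\subsubsection{Two quotients of $\C^3$}

Let $A\in\SL(3,\C)$ be diagonal, expanding a plane and contracting a line. If we delete the plane and divide by $A$, the line becomes an elliptic curve. If we delete the line instead, the plane becomes a Hopf surface. The two quotients agree away from these submanifolds and share a holomorphic volume form. In \S\ref{surgery} we show that passing from the first to the second kills a loop in the elliptic curve, which we have considerable freedom to choose, and kills the homology class of the curve as well.

Surgery involving Hopf surfaces in threefolds goes back to Tsuji \cite{tsuji}. The operation is also related to Kodaira's logarithmic transformations and to the wall-crossings of Bosio--Meersseman \cite{BM}. Our contribution is to carry it out compatibly with a volume form and to find threefolds on which it has the desired effect.

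\subsubsection{The threefolds}

In \S\ref{product} we build a quotient of $\C^3$ with $H_1\cong H_2\cong\Z$, in which a single elliptic curve accounts for both groups. One surgery turns it into $S^3\times S^3$. Like the complex six-spheres of \cite{AC,engel}, the result is fibred over $\CP^1$ by complex tori, although we use no results from those articles.

In \S\ref{fundamental} we start from a quotient of $\SL(2,\C)$, twisted as in \cite{ghys,FP}. Closed geodesics of the underlying hyperbolic 3-manifold lift to elliptic curves, and surgery on these imposes relations on the fundamental group.

In \S\ref{deformation} we follow the orbifold method of \cite{FP}, with $\Z_2\times\Z_2$ in place of a cyclic group. The singular curves are then rational and the resolution has $b_3=2$. This forces the periods of $\Omega$ to be constant under deformation, and these periods detect hyperbolic volume.

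\section{Elliptic curves and Hopf surfaces}\label{surgery}

Homology has integer coefficients, and $e$ denotes the Euler characteristic.

\subsection{The model surgery}

Given a lattice $\Lambda\subset\C$ and a character $\chi\colon\Lambda\to\U(1)$, let $Y$ be the quotient of $\C^3$ by the action
\begin{equation}\label{model}
\lambda\cdot(z,w,u)=\bigl(\chi(\lambda)z,\ w+\lambda,\ \chi(\lambda)^{-1}u\bigr).
\end{equation}
It contains the elliptic curve $C=\{z=u=0\}$, with $\pi_1(C)=\Lambda$. We call an elliptic curve in a threefold \emph{standard} if it has a neighbourhood biholomorphic to a neighbourhood of $C$ in some such $Y$, the two curves corresponding.

\begin{proposition}\label{surgery prop}
Let $X_0$ be a compact complex threefold with trivial canonical bundle and $C\subset X_0$ a standard elliptic curve. Let $\lambda_0\in\Lambda$ be primitive, with $\chi(\lambda_0)\neq1$. Then there is a compact complex threefold $X$ with trivial canonical bundle, containing a Hopf surface $D\cong S^1\times S^3$, such that $X\setminus D\cong X_0\setminus C$. Moreover:
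\begin{enumerate}
\item $X$ is obtained by replacing a tubular neighbourhood $U$ of $C$ with a disc bundle $V\to D$. The boundary of a fibre of $V$ represents $\lambda_0\in\Lambda=\pi_1(\partial U)$, and $\pi_1(V)=\Lambda/\Z\lambda_0$.
\item $D=(\C^2\setminus0)/\langle\diag(\alpha_1,\alpha_2)\rangle$, where $|\alpha_1|,|\alpha_2|>1$ and
\[
|\alpha_1\alpha_2|=\exp\bigl(2\pi\area(\C/\Lambda)/|\lambda_0|^2\bigr).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Rescale $w$ so that $\lambda_0=1$ and $\Lambda=\Z+\Z\tau$ with $\im\tau>0$. Write $\chi(1)=e^{2\pi i\theta}$ with $0<\theta<1$. The functions
\[
x_1=e^{-2\pi i\theta w}z,\qquad x_2=e^{-2\pi i(1-\theta)w}u,\qquad x_3=e^{2\pi iw}
\]
are invariant under $\lambda_0$ and identify $\C^3/\Z\lambda_0$ with $\C^2\times\C^*$. In these coordinates $\tau$ acts by $A=\diag(\alpha_1,\alpha_2,\alpha_3)$, where
\[
\alpha_1=\chi(\tau)e^{-2\pi i\theta\tau},\qquad
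\alpha_2=\chi(\tau)^{-1}e^{-2\pi i(1-\theta)\tau},\qquad
\alpha_3=e^{2\pi i\tau}.
\]
Thus $\det A=1$, $|\alpha_1|,|\alpha_2|>1$ and $|\alpha_1\alpha_2|=e^{2\pi\im\tau}$. We have $Y=(\C^2\times\C^*)/\langle A\rangle$, and we put
\[
Y'=\bigl((\C^2\setminus0)\times\C\bigr)/\langle A\rangle .
\]
This is a line bundle over the Hopf surface $D=\{x_3=0\}$, and $Y'\setminus D=Y\setminus C$.

Consider the $A$-invariant function
\[
r=|z|^2+|u|^2=|x_1|^2|x_3|^{2\theta}+|x_2|^2|x_3|^{2-2\theta}.
\]
It is continuous on both $Y$ and $Y'$, with zero sets $C$ and $D$ respectively. On each fibre of $Y'\to D$ it increases strictly from $0$ to $\infty$ with $|x_3|$. So it is proper on both spaces, and $V=\{r\leq\epsilon\}\subset Y'$ is a disc bundle over $D$. For small $\epsilon$ we regard $U=\{r\leq\epsilon\}\subset Y$ as a subset of $X_0$. Gluing $\{r<\epsilon\}\subset Y'$ to $X_0\setminus C$ along $\{0<r<\epsilon\}$ gives a compact Hausdorff complex manifold $X$. The circle on which only $\arg x_3$ varies represents $\lambda_0$, so (1) and (2) hold.

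The form $dx_1\wedge dx_2\wedge dx_3$ is $A$-invariant, so it trivialises the canonical bundles of both $Y$ and $Y'$. On $U$, a holomorphic volume form of $X_0$ equals $g\,dx_1\wedge dx_2\wedge dx_3$, with $g$ and $1/g$ bounded. By Riemann's extension theorem both functions extend across $D$. Hence the form extends to $X$ without zeros.
\end{proof}

We say that $X$ is obtained by \emph{surgery on $(C,\lambda_0)$}.

\subsection{The effect on topology}

\begin{lemma}\label{topology}
We have $e(X)=e(X_0)$, and $\pi_1(X)$ is the quotient of $\pi_1(X_0)$ by the normal closure of the image of $\lambda_0$. There is an exact sequence
\[
0\to H_2(X_0)/\Z[C]\to H_2(X)\to\Z\xrightarrow{\,1\mapsto\lambda_0\,}H_1(X_0)\to H_1(X)\to0 .
\]
\end{lemma}

\begin{proof}
The first claim holds because $e(C)=e(D)=0$. Let $X^\circ$ be the complement in $X_0$ of the interior of $U$. Since $C$ has real codimension four, $X^\circ\to X_0$ induces isomorphisms on $\pi_1$, $H_1$ and $H_2$. So does the $S^3$-bundle $\partial U\to C$. The claim about $\pi_1$ is now van Kampen's theorem for $X=X^\circ\cup V$. As $H_2(V)=0$, the Mayer--Vietoris sequence reads
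\[
\Z[C]\to H_2(X_0)\to H_2(X)\to\Lambda\to H_1(X_0)\oplus\Lambda/\Z\lambda_0\to H_1(X)\to0,
\]
and we cancel $\Lambda/\Z\lambda_0$.
\end{proof}

To identify diffeomorphism types we use Wall's theorem \cite{wall}. It says that a closed oriented simply-connected spin 6-manifold with torsion-free homology is determined up to diffeomorphism by $b_3$ together with the group $H^2$, its trilinear cup form and the linear form given by $p_1$.

\section{Complex structures on $S^3\times S^3$}\label{product}

This section is devoted to the following result.

\begin{theorem}\label{S3S3}
There are infinitely many pairwise non-biholomorphic complex structures on $S^3\times S^3$ with trivial canonical bundle.
\end{theorem}

Lemma~\ref{topology} tells us to look for a threefold $X_0$ in which $[C]$ generates $H_2$ and $\lambda_0$ normally generates $\pi_1$. We first find a suitable group and then make it act on $\C^3$. The quotient will be a solvmanifold; for a general study of solvmanifolds with trivial canonical bundle see \cite{FOU}.

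\subsection{A solvable group}

Let $F$ be the free group on $x,y$, with lower central series $F=F_1\supset F_2\supset\cdots$. Write $[g,h]=ghg^{-1}h^{-1}$ and $\beta=[x,y]$. Set
\[
N=F/F_4,\qquad \tilde N=F/F_5,\qquad W=F_4/F_5 .
\]
Define an endomorphism of $F$ by
\[
\varphi(x)=y^{-1}[x,\beta],\qquad\varphi(y)=yx .
\]
(Without the factor $[x,\beta]$ this is the monodromy of the trefoil.) On $F/F_2=\Z^2$ it acts by $x\mapsto-y$, $y\mapsto x+y$, with eigenvalues $\zeta^{\pm1}$, where $\zeta=e^{\pi i/3}$. In particular it induces automorphisms of the nilpotent groups $N$ and $\tilde N$. Let $W_\varphi=W/(\varphi-1)W$.

\begin{lemma}\label{coinvariants}
We have $W_\varphi\cong\Z$. The element $\varphi(\beta)\beta^{-1}\in\tilde N$ lies in $W$ and generates $W_\varphi$.
\end{lemma}

\begin{proof}
The map $vv'\mapsto[v,[v',\beta]]$ is an isomorphism $\mathrm{Sym}^2(\Z^2)\to W$. It is well defined by the Jacobi identity, and it takes $x^2,xy,y^2$ to Hall's basis of $W$, up to signs \cite[Ch.~5]{MKS}. Since $\varphi$ fixes $\beta$ modulo $F_3$, the isomorphism is $\varphi$-equivariant. Now $\varphi$ permutes the basis
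\[
xy,\qquad -y(x+y),\qquad -x(x+y)
\]
cyclically. So $W_\varphi\cong\Z$, generated by any one of these elements.

Put $c=[x,\beta]$. We have $[y^{-1},yx]=\beta$, and $[c,yx]$ is central in $\tilde N$. Therefore
\[
\varphi(\beta)=[y^{-1}c,yx]=[c,yx]\,\beta\qquad\text{in }\tilde N .
\]
The element $[c,yx]\in W$ corresponds to $-x(x+y)$.
\end{proof}

Let $\Gamma=N\rtimes_\varphi\langle t\rangle$, where $t$ has infinite order and $tnt^{-1}=\varphi(n)$. By Lemma~\ref{coinvariants}, $t$ and $\beta$ commute in $\Gamma$.

\begin{lemma}\label{group homology}
$H_1(\Gamma)\cong\Z$ is generated by $t$, and $H_2(\Gamma)\cong\Z$ is generated by the fundamental class of the subgroup $\langle t,\beta\rangle\cong\Z^2$.
\end{lemma}

\begin{proof}
On $H_1(N)=\Z^2$ the map $\varphi-1$ has determinant $1$. By Hopf's formula, $H_2(N)=W$. The Wang sequence then gives $H_1(\Gamma)=\Z t$ and $H_2(\Gamma)=W_\varphi$.

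The group $(\tilde N/(\varphi-1)W)\rtimes\langle t\rangle$ is a central extension of $\Gamma$ by $W_\varphi$. Its class defines a homomorphism $H_2(\Gamma)\to W_\varphi$. On the class of the torus spanned by two commuting elements, this takes the value of the commutator of their lifts, up to sign. For $t$ and $\beta$ that commutator is $\varphi(\beta)\beta^{-1}$, a generator. Since both groups are infinite cyclic, the torus generates $H_2(\Gamma)$.
\end{proof}

\subsection{An affine action}

Let $4\times4$ matrices act on column vectors $(1,z,w,u)$, and put
\[
m(a,b,c)=\begin{pmatrix}0&0&0&0\\ a&0&0&0\\ b&\bar a&0&0\\ c&0&\bar a&0\end{pmatrix}.
\]
One computes
\[
[m(a,b,c),m(a',b',c')]=m(0,\ \bar aa'-a\bar a',\ \bar ab'-\bar a'b).
\]
So $\n=\{m(a,b,c):b\in i\R\}$ is the free 3-step nilpotent real Lie algebra on the plane $\{m(a,0,0)\}$. The element $\exp m(a,b,c)$ sends $(z,w,u)$ to
\begin{equation}\label{exp}
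\Bigl(z+a,\ \ w+\bar az+b+\tfrac12|a|^2,\ \ u+\bar aw+\tfrac12\bar a^2z+c+\tfrac12\bar ab+\tfrac16\bar a|a|^2\Bigr).
\end{equation}
It follows that $\exp\n$ preserves the function $h=\re w-\frac12|z|^2$ and acts simply transitively on each of its level sets.

For $p\in\C$ define
\[
T_p(z,w,u)=(\zeta z,\ w+p,\ \bar\zeta u).
\]
This map adds $\re p$ to $h$. It normalises $\exp\n$, since
\[
\Ad(T_p)\,m(a,b,c)=m\bigl(\zeta a,\ b,\ \bar\zeta(c-p\bar a)\bigr).
\]

\begin{lemma}\label{action}
There is an embedding of $N$ as a cocompact lattice in $\exp\n$, and a number $p$ with $\re p\neq0$, such that conjugation by $T_p$ induces $\varphi$. The element $\beta$ acts by $w\mapsto w+b_0$ for some non-zero $b_0\in i\R$.
\end{lemma}

\begin{proof}
Let $\f$ be the free 4-step nilpotent real Lie algebra on two generators, with lower central series $\f_j$. By Malcev's theory \cite[Ch.~II]{raghunathan}, $\tilde N$ is a cocompact lattice in $\exp\f$, each $F_j/F_5$ is a cocompact lattice in $\exp\f_j$, and $\varphi$ extends to an automorphism of $\f$. Let $\varphi=\varphi_s\varphi_u$ be its Jordan decomposition; both factors are automorphisms.

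Choose a $\varphi_s$-invariant complement $\mathfrak a$ to $\f_2$, and identify it with $\C$ so that $\varphi_s$ acts as multiplication by $\zeta$. Grade $\f$ by placing $\mathfrak a$ in degree one. In degrees $1,2,3,4$ the eigenvalues of $\varphi_s$ are, respectively,
\[
\zeta^{\pm1};\qquad 1;\qquad\zeta^{\pm1};\qquad 1,\ \zeta^{\pm2}.
\]
The map $a\mapsto m(a,0,0)$ extends to an isomorphism $\f/\f_4\to\n$, which carries $\varphi_s$ to $\Ad(T_0)$. This gives the embedding of $N$.

The map $\varphi_u-1$ sends $\mathfrak a$ into $\f_2$ and commutes with $\varphi_s$. By the list of eigenvalues it sends $\mathfrak a$ into degree three. In $\n$ it therefore has the form $m(a,0,0)\mapsto m(0,0,\ell(a))$, with $\ell$ real-linear and $\ell(\zeta a)=\bar\zeta\ell(a)$. Hence $\ell(a)=-p\bar a$ for some $p\in\C$. Now $\varphi$ and $\Ad(T_p)$ agree on generators, and so on all of $\n$.

Modulo $\f_4$, the element $\log\beta$ is non-zero and fixed by $\varphi$, hence by $\varphi_s$. So $\log\beta=\eta+\nu$, with $\eta\neq0$ of degree two and $\nu\in\f_4$. This proves the last assertion.

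Suppose that $\re p=0$. Then $m(0,p,0)$ lies in $\n$ and is the image of an element $\eta'\in\f$ of degree two. The automorphisms $\varphi_u$ and $\exp(\ad\eta')$ of $\f$ agree on $\mathfrak a$, so they are equal. The degree two part of $\f$ is a line, so $\varphi_u$ fixes $\eta$, and hence so does $\varphi$. But then $\varphi(\beta)\beta^{-1}=\exp(\varphi\nu-\nu)$ vanishes in $W_\varphi\otimes\R$. This contradicts Lemma~\ref{coinvariants}.
\end{proof}

Let $t$ act by $T_p$. The group $N$ acts freely, properly and cocompactly on the level sets of $h$, whilst $t$ translates $h$. Hence
\[
X_0=\C^3/\Gamma
\]
is a compact aspherical complex threefold. It fibres over a circle, so $e(X_0)=0$. All of our affine maps have determinant one, so $dz\wedge dw\wedge du$ descends to $X_0$.

\begin{lemma}\label{axis}
The image of the $w$-axis is a standard elliptic curve $C\subset X_0$. Its lattice is $\Lambda=\Z p+\Z b_0$, with $\chi(p)=\zeta$ and $\chi(b_0)=1$, and $[C]$ generates $H_2(X_0)$.
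\end{lemma}

\begin{proof}
The subgroup $\langle t,\beta\rangle$ acts as in (\ref{model}), with the stated $\Lambda$ and $\chi$. We claim that no other element of $\Gamma$ takes a point of the axis back to the axis. Since $t$ preserves the axis, it is enough to consider $n=\exp m(a,b,c)\in N$. If $n$ does this, then (\ref{exp}) gives $a=0$ and then $c=0$. The first condition means that $n\in F_2/F_4$, so that $n=\beta^jn'$ with $n'\in F_3/F_4$. The group $F_3/F_4$ acts faithfully by translations in $u$, so the second condition gives $n'=1$.

The local biholomorphism $\C^3/\langle t,\beta\rangle\to X_0$ is thus injective on the compact curve $\{z=u=0\}$, and therefore on a neighbourhood of it. The statement about $[C]$ is Lemma~\ref{group homology}.
\end{proof}

\subsection{The diffeomorphism type}

For $k\in\Z$, let $X^{(k)}$ be obtained from $X_0$ by surgery on $(C,p+kb_0)$, and let $D^{(k)}$ be the resulting Hopf surface. The surgery is allowed because $p+kb_0$ is primitive and $\chi(p+kb_0)=\zeta$.

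\begin{proposition}
$X^{(k)}$ is diffeomorphic to $S^3\times S^3$.
\end{proposition}

\begin{proof}
The loop $p+kb_0$ represents $t\beta^k$, which generates $H_1(\Gamma)\cong\Z$. By Lemma~\ref{topology}, $\pi_1(X^{(k)})$ is a perfect quotient of the solvable group $\Gamma$, so it is trivial. In the exact sequence of that lemma, $H_2(X_0)/\Z[C]=0$ and $\Z\to H_1(X_0)$ is injective. Thus $H_2(X^{(k)})=0$. By duality the homology is torsion-free and $H^2=0$. Finally $e(X^{(k)})=0$ gives $b_3=2$, and Wall's theorem applies.
\end{proof}

\subsection{Telling the structures apart}

\begin{lemma}\label{two surfaces}
$X^{(k)}$ contains at most two Hopf surfaces.
\end{lemma}

\begin{proof}
The group $\Gamma$ acts on the coordinate $z$ through a lattice of translations extended by rotation by $\zeta$. The quotient is $\CP^1$, so we obtain a holomorphic map $f\colon X_0\to\CP^1$. The kernel of the action on $z$ is generated by $F_2/F_4$ and $t^6$, and it acts on each plane $z=\mathrm{const}$ by translations. Hence the general fibre of $f$ is a complex torus. Every reduced fibre is a free finite quotient of a torus, and in particular is K\"ahler.

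Near $C$ the map is given by $z^6$. As $|z|^2\leq r$, it extends to a holomorphic map $f\colon X^{(k)}\to\CP^1$ which is constant on $D^{(k)}$. Only one fibre has changed, and it now has two irreducible components.

Let $S\subset X^{(k)}$ be an irreducible compact surface. If $f$ were non-constant on $S$, then $S$ would cut out a non-zero effective divisor on a general fibre. This divisor would be null-homologous because $H^2(X^{(k)})=0$, which is impossible on a torus. So $S$ is a component of a fibre. If $S$ is a Hopf surface, it must be one of the two components of the modified fibre.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{S3S3}]
A biholomorphism between two of the surfaces $D^{(k)}$ lifts to $\C^2\setminus0$ and extends over the origin by Hartogs' theorem. So $|\alpha_1\alpha_2|$ is a biholomorphic invariant. By Proposition~\ref{surgery prop} it equals $\exp(2\pi\area(\C/\Lambda)/|p+kb_0|^2)$, which takes infinitely many values. By Lemma~\ref{two surfaces}, infinitely many of the $X^{(k)}$ are pairwise non-biholomorphic.
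\end{proof}

\section{Arbitrary fundamental groups}\label{fundamental}

We now apply the surgery to quotients of $\SL(2,\C)$, in order to prove

\begin{theorem}\label{groups}
Let $G$ be a finitely presented group. For every sufficiently large $k$ there is a compact complex threefold $X$ with trivial canonical bundle such that
\[
\pi_1(X)\cong G,\qquad b_2(X)=b_1(G)+k,\qquad b_3(X)=2k+2 .
\]
\end{theorem}

\subsection{Elliptic curves from closed geodesics}

Recall from \cite{FP} that $\SL(2,\C)$ has a bi-invariant holomorphic volume form, and that it is an $S^3$-bundle over $H^3=\SU(2)\backslash\SL(2,\C)$. Let $M$ be a closed oriented hyperbolic 3-manifold. Since $M$ is spin, its fundamental group lifts to a subgroup $\Gamma\subset\SL(2,\C)$.

Write $d(w)=\diag(e^w,e^{-w})$, and let $T$ be the group of these matrices. Given a homomorphism $\psi\colon\Gamma\to\Z$, let $\Gamma$ act on $\SL(2,\C)$ by
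\[
\gamma\cdot g=d\bigl(\tfrac{\pi i}2\psi(\gamma)\bigr)\,g\,\gamma^{-1}.
\]
This is an instance of Ghys's twisting \cite{ghys}. The left-hand factor lies in $\SU(2)$, so the action covers the usual one on $H^3$. The quotient $X_0$ is thus a compact threefold with trivial canonical bundle, and it is an $S^3$-bundle over $M$. In particular $\pi_1(X_0)=\Gamma$, $H_2(X_0)\cong H_2(M)$, $b_1(X_0)=b_2(X_0)$ and $e(X_0)=0$.

\begin{lemma}\label{geodesics}
Let $\gamma_1,\dots,\gamma_k\in\Gamma$ be pairwise non-conjugate, with $\psi(\gamma_j)=1$. Then $X_0$ contains disjoint, null-homologous, standard elliptic curves $C_1,\dots,C_k$ with the following property. Each $\pi_1(C_j)$ contains a primitive element $\lambda_j$ which represents $\gamma_j$ and has $\chi(\lambda_j)=-1$.
\end{lemma}

\begin{proof}
Write $\gamma_j=h_jd(\ell_j)h_j^{-1}$, where $\re\ell_j\neq0$. On a neighbourhood of the coset $Th_j^{-1}$ use the coordinates $(z,w,u)\in\C\times(\C/2\pi i\Z)\times\C$ given by
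\[
g=\begin{pmatrix}1&z\\0&1\end{pmatrix}\begin{pmatrix}1&0\\u&1\end{pmatrix}d(w)\,h_j^{-1}.
\]
Then $\gamma_j$ acts by $(z,w,u)\mapsto(-z,w+\lambda_j,-u)$, where $\lambda_j=\frac{\pi i}2-\ell_j$. The quotient by $\gamma_j$ is the model (\ref{model}), with $\Lambda=2\pi i\Z+\lambda_j\Z$, $\chi(2\pi i)=1$ and $\chi(\lambda_j)=-1$. Let $C_j$ be the image of $Th_j^{-1}$ in $X_0$.

Suppose that $\delta\in\Gamma$ takes a point of $Th_i^{-1}$ into $Th_j^{-1}$. Then $h_j^{-1}\delta h_i\in T$, and so $\delta\gamma_i\delta^{-1}$ lies in $\Gamma\cap h_jTh_j^{-1}$. Abelian subgroups of $\Gamma$ are cyclic, and this one is generated by $\gamma_j$ because $\psi(\gamma_j)=1$. Applying $\psi$ again gives $\delta\gamma_i\delta^{-1}=\gamma_j$. Hence $i=j$, and then $\delta\in\Gamma\cap h_jTh_j^{-1}=\langle\gamma_j\rangle$.

It follows, as in Lemma~\ref{axis}, that the $C_j$ are disjoint and standard. Each one projects to a closed geodesic of $M$, so it is zero in $H_2(X_0)\cong H_2(M)$.
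\end{proof}

\subsection{Choosing the geodesics}

The following fact is well known.

\begin{lemma}\label{large}
For every $n$ there is a closed oriented hyperbolic 3-manifold whose fundamental group surjects onto the free group of rank $n$.
\end{lemma}

\begin{proof}
Take the reflection group of the right-angled hyperbolic dodecahedron, and choose three pairwise disjoint faces. Killing the other nine reflections gives a surjection onto $\Z_2*\Z_2*\Z_2$. This group has free subgroups of finite index and arbitrarily large rank. Intersect the preimage of one of them with a torsion-free, orientation-preserving subgroup of finite index.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{groups}]
Suppose that $G$ has $n$ generators. Choose $\Gamma$ surjecting onto the free group on $g_1,\dots,g_n,a,b$. Map this free group onto $G$, sending the $g_i$ to the generators and $a,b$ to $1$. Let $R$ be the kernel of $\Gamma\to G$, and let $\psi\colon\Gamma\to\Z$ be the exponent sum of $a$.

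Since $\Gamma$ is finitely generated and $G$ is finitely presented, $R$ is the normal closure of finitely many elements $\kappa_i$. Let $\gamma\in R$ be a preimage of $a$. Then $R$ is also normally generated by $\gamma$ and the elements $\kappa_i\gamma^{1-\psi(\kappa_i)}$, all of which have $\psi=1$. We keep just one of these from each conjugacy class. Preimages of the words $ab^j$ give infinitely many conjugacy classes in $R$ with $\psi=1$. So for every large $k$ we can extend our list to normal generators $\gamma_1,\dots,\gamma_k$ of $R$ which satisfy the hypotheses of Lemma~\ref{geodesics}.

Let $X$ be the result of surgery on each $(C_j,\lambda_j)$ in turn, using disjoint neighbourhoods. By Lemma~\ref{topology}, $\pi_1(X)=\Gamma/R=G$ and $e(X)=0$. At each stage the remaining curves are still null-homologous, since a bounding 3-chain can be moved off the curve being replaced. The exact sequence of Lemma~\ref{topology} then shows that every surgery increases $b_2-b_1$ by one. Thus $b_2(X)=b_1(G)+k$, and $e(X)=0$ gives $b_3(X)=2k+2$.
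\end{proof}

\subsection{Higher dimensions}

\begin{corollary}\label{higher}
Fix $n\geq1$. Every finitely presented group is the fundamental group of a compact complex $n$-fold with trivial canonical bundle if and only if $n\geq3$.
\end{corollary}

\begin{proof}
For $n\leq2$ the only such manifolds are tori, K3 surfaces and primary Kodaira surfaces, whose fundamental groups are nilpotent. For $n\geq5$, multiply $X$ by a smooth hypersurface of degree $n-1$ in $\CP^{n-2}$.

For $n=4$, choose the $\gamma_j$ so that $\gamma_3,\dots,\gamma_k$ already normally generate $R$. Let $D_1,D_2\subset X$ be the Hopf surfaces coming from $\gamma_1,\gamma_2$. Small loops around $D_1$ and $D_2$ are then contractible in $X\setminus(D_1\cup D_2)$. So there are classes $S_1,S_2\in\pi_2(X)$ with $S_i\cdot D_j=\delta_{ij}$.

The line bundles $\mathcal O(D_1)$ and $\mathcal O(D_2)$ define a principal $(\C^*)^2$-bundle over $X$. The homomorphism
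\[
(\C^*)^2\to E=\C/\Z[i],\qquad(e^{2\pi is_1},e^{2\pi is_2})\mapsto s_1+is_2
\]
turns it into a holomorphic principal $E$-bundle $Z\to X$. The canonical bundle of $Z$ is pulled back from $X$, so it is trivial. The boundary map $\pi_2(X)\to\pi_1(E)$ sends $S_1,S_2$ to a basis, so $\pi_1(Z)\cong G$.
\end{proof}

\section{Infinitely many deformation classes}\label{deformation}

Call two threefolds with trivial canonical bundle \emph{deformation equivalent} if they are joined by a chain of proper holomorphic submersions over connected reduced bases, all of whose fibres have trivial canonical bundle.

\begin{theorem}\label{classes}
There is a closed simply-connected 6-manifold, with torsion-free homology, $b_2=3$ and $b_3=2$, which carries infinitely many complex structures with trivial canonical bundle, no two of them deformation equivalent.
\end{theorem}

\subsection{The period lattice}

Our invariant comes from the simplest case of Griffiths transversality.

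\begin{lemma}\label{periods}
Let $X$ be a compact threefold with holomorphic volume form $\Omega$ and $b_3=2$. The periods of $\Omega$ on $H_3(X)$ form a lattice $L\subset\C$, with $2\area(\C/L)=|\int_X\Omega\wedge\bar\Omega|$. Up to multiplication by a non-zero complex number, $L$ depends only on the deformation class of $X$.
\end{lemma}

\begin{proof}
Let $a,b$ be the periods on a symplectic basis of $H_3(X)$ modulo torsion. Then $\int\Omega\wedge\bar\Omega=\pm(a\bar b-b\bar a)$. This is non-zero, which proves the first claim.

For the second it suffices to consider a family $X_s$ over a disc. Since $h^0(X_s,K_{X_s})=1$ is constant, Grauert's theorem provides volume forms $\Omega_s$ depending holomorphically on $s$. Trivialise the family smoothly, and let a dot denote differentiation in any real direction in the disc. Locally $\Omega_s$ is a product of three 1-forms, so $\Omega_s\wedge\dot\Omega_s=0$. Integrating gives $a\dot b-b\dot a=0$. Hence $b/a$ is constant.
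\end{proof}

\subsection{Orbifolds from the Borromean rings}

Let $\Delta=\{1,\sigma_1,\sigma_2,\sigma_3\}$ be the group of half-turns about the coordinate axes of $\R^3\subset S^3$. Realise the Borromean rings as three ellipses centred at the origin, one in each coordinate plane, with axes along the coordinate axes. Each ellipse is $\Delta$-invariant. Let $M_n$ be obtained by $1/n$ Dehn surgery on all three components.

\begin{lemma}\label{borromean}
For large $n$, $M_n$ is a hyperbolic integral homology sphere on which $\Delta$ acts faithfully by orientation-preserving isometries. The action has a fixed point, and the space $M_n/\Delta$ is simply connected. The volumes $\Vol(M_n)$ converge to a positive limit, which none of them equals.
\end{lemma}

\begin{proof}
The linking numbers vanish, so $M_n$ is a homology sphere. The complement of the Borromean rings is hyperbolic. By Thurston's Dehn surgery theorem \cite[Chs.~5, 6]{thurston}, $M_n$ is hyperbolic for large $n$, and its volume is strictly less than that of the complement and converges to it.

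On each boundary torus of the link exterior, $\Delta$ acts in meridian--longitude coordinates by maps $v\mapsto\pm v+\mathrm{const}$, and both signs occur. Such an action extends over any Dehn filling. The origin remains a fixed point. A smooth action of a finite group on a closed hyperbolic 3-manifold is smoothly conjugate to an isometric one \cite{DL}, so we may take the action to be isometric.

The quotient of each boundary torus is a sphere. The quotient of each solid torus, old or new, retracts to an interval. By van Kampen's theorem, $\pi_1(M_n/\Delta)=\pi_1(S^3/\Delta)=1$.
\end{proof}

Fix such an $M=M_n$. By Smith theory, the fixed set of $\sigma_i$ in $M$ is a single circle $\ell_i$. Put a lift of the fixed point at the base point of $H^3$. Then $\Delta\subset\PSL(2,\C)$ is the image of a quaternion group $Q_8\subset\SU(2)$.

As $H^1(M;\Z_2)=0$, the lift $\Gamma\subset\SL(2,\C)$ of $\pi_1(M)$ is unique, and so it is normalised by $Q_8$. Conjugation by $Q_8$ therefore defines an action of $\Delta$ on
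\[
P=\SL(2,\C)/\Gamma .
\]
This action preserves the holomorphic volume form and covers the action on $M$. Being a principal $\SU(2)$-bundle over $M$, the manifold $P$ has the homology of $S^3\times S^3$.

The involution $\sigma_i$ acts on the fibres over $\ell_i$ by a continuous family of involutions in $\SO(4)$. Over the base point it is conjugation by an element of order four in $\SU(2)$, which fixes a circle. So the fixed set of $\sigma_i$ in $P$ is a circle bundle over $\ell_i$. It is a complex submanifold, and hence a connected elliptic curve $C_i$.

At a fixed point of $\Delta$, such as the identity coset, the action is locally that of the diagonal matrices with entries $\pm1$ in $\SL(3,\C)$. So $\sigma_2$ acts on $C_1$ as a non-trivial involution with a fixed point. It therefore has exactly four fixed points, and the quotient is $\CP^1$. The same holds for the other indices. Thus $\Sigma=C_1\cup C_2\cup C_3$ consists of three elliptic curves which meet exactly in the four fixed points of $\Delta$.

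\subsection{The resolution and its topology}

Along the image of $\Sigma$, away from these four points, $P/\Delta$ is locally $\C\times\C^2/\pm1$, and we resolve it by blowing up the singular curve. Near each of the four points we use the symmetric toric crepant resolution of $\C^3/\Delta$, which also appears in \cite{FP2}. Its fan is obtained by joining the midpoints of the sides of a triangle. It has three exceptional divisors, each pair of which meet in a rational curve that is a $(-1)$-curve in both. These three curves meet at one point and form the central fibre. Off the central fibre this resolution is the blow-up just described, so the local resolutions fit together.

We obtain a threefold $X=X_n$ with trivial canonical bundle and exceptional divisor $D=D_1\cup D_2\cup D_3$. Each $D_i$ is a conic bundle over $C_i/\Delta\cong\CP^1$ with four singular fibres, each a pair of $(-1)$-curves. So $K_{D_i}^2=4$ and $e(D_i)=8$. The normal bundle of $D_i$ is $K_{D_i}$, which gives, for $i\neq j$,
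\begin{equation}\label{numbers}
D_i^3=4,\qquad D_i^2D_j=-4,\qquad D_1D_2D_3=4,\qquad c_2\cdot D_i=e(D_i)-K_{D_i}^2=4 .
\end{equation}

\begin{lemma}
$X$ is simply connected.
\end{lemma}

\begin{proof}
Since $\Sigma$ has real codimension four, $X\setminus D=(P\setminus\Sigma)/\Delta$ has fundamental group $\Gamma\rtimes\Delta$. This is the orbifold fundamental group of $M/\Delta$. A small loop around $D_i$ represents $\sigma_i$, so $\pi_1(X)$ is a quotient of $\Gamma\rtimes\Delta$ in which all three $\sigma_i$ are trivial.

Because each $\ell_i$ is connected, every non-trivial element of $\Gamma\rtimes\Delta$ with a fixed point in $H^3$ is conjugate to some $\sigma_i$. By Armstrong's theorem \cite{armstrong}, the quotient by all such elements is $\pi_1(M/\Delta)$, which is trivial.
\end{proof}

\begin{proposition}\label{finite}
Each $X_n$ has torsion-free homology, $b_2=3$ and $b_3=2$. The $X_n$ fall into finitely many diffeomorphism types.
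\end{proposition}

\begin{proof}
There is an exact sequence
\[
H_2(X\setminus D)\to H_2(X)\to H^4(D)\cong\Z^3,
\]
in which the second map records intersection numbers with the $D_i$. We show that the first map is zero.

The group $\Delta$ acts freely on $P\setminus\Sigma$, and $H_1(P\setminus\Sigma)=H_2(P\setminus\Sigma)=0$. So the classifying map identifies $H_2(X\setminus D)$ with $H_2(\Delta)=\Z_2$. The same reasoning applies to $B\setminus\Sigma$, where $B$ is a small invariant ball about a fixed point of $\Delta$. Hence the generator of $H_2(X\setminus D)$ is carried by $(B\setminus\Sigma)/\Delta$. The resolution of $B/\Delta$ is homotopy equivalent to its central fibre, a wedge of three 2-spheres. Its second homology has no torsion, so the generator dies there.

Thus $H_2(X)$ embeds in $\Z^3$, and by duality all of the homology is torsion-free. A general fibre $f_j$ of $D_j\to\CP^1$ has $D_i\cdot f_j=-2\delta_{ij}$. Therefore $(2\Z)^3\subset H_2(X)\subset\Z^3$, and $b_2=3$.

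Inclusion--exclusion gives $e(\Sigma)=-8$ and $e(D)=3\cdot8-3\cdot8+4=4$. So
\[
e(X)=\tfrac14\bigl(e(P)-e(\Sigma)\bigr)+e(D)=6,
\]
whence $b_3=2$.

There are finitely many possibilities for the lattice $H_2(X)\subset\Z^3$, and so for its dual $H^2(X)$ inside the rational span of the $D_i$. On this span, the cup form and $p_1=-2c_2$ are given by (\ref{numbers}), independently of $n$. Since $c_1=0$, the manifold is spin, and Wall's theorem finishes the proof.
\end{proof}

\subsection{Recovering the volume from the periods}

\begin{proof}[Proof of Theorem~\ref{classes}]
Fix a bi-invariant holomorphic volume form on $\SL(2,\C)$. Let $\Omega$ be the induced form on $X_n$, and let $L_n$ be its period lattice. The form $\Omega\wedge\bar\Omega$ comes from a Haar measure and $|\Delta|=4$. So, by Lemma~\ref{periods}, $\area(\C/L_n)$ is a fixed positive multiple of $\Vol(M_n)$.

A fibre of $P\to M_n$ which misses $\Sigma$ gives a 3-cycle in $X_n$. Its period $v\in L_n$ is the integral of $\Omega$ over $\SU(2)$. This is independent of $n$, and it is non-zero because $\SU(2)$ is a real form of $\SL(2,\C)$. Hence there is a constant $\kappa>0$ such that
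\[
\kappa\Vol(M_n)\in\mathcal S(L_n),\qquad\text{where }\ \mathcal S(L)=\bigl\{\area(\C/L)/|v|^2:0\neq v\in L\bigr\}.
\]
The set $\mathcal S(L)$ is unchanged when $L$ is rescaled, and its only accumulation point is $0$. By Lemma~\ref{borromean}, it can contain $\kappa\Vol(M_n)$ for only finitely many $n$. So, by Lemma~\ref{periods}, each deformation class contains only finitely many of the $X_n$. By Proposition~\ref{finite}, some diffeomorphism type contains infinitely many of them.
\end{proof}

\section{Concluding remarks}\label{concluding}

\subsection{Deformation classes on smaller manifolds}

The natural common strengthening of Theorems~\ref{S3S3} and~\ref{classes} is one we have not been able to prove.

\begin{question}
Do the complex structures with trivial canonical bundle on $S^3\times S^3$ form infinitely many deformation classes?
\end{question}

By Lemma~\ref{periods} it would be enough to find infinitely many period lattices up to scale. Our hyperbolic examples have varying periods, but the elliptic curves of \S\ref{fundamental} are null-homologous, so surgery on them always increases $b_3$.

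The corresponding question of Fine and Panov for $2(S^3\times S^3)\#(S^2\times S^4)$ also remains open. There $b_3=4$, and transversality no longer forces the periods to be constant.

\subsection{Balanced metrics}

The threefolds of Theorems~\ref{S3S3} and~\ref{groups} contain Hopf surfaces, so they are not K\"ahler. Those of Theorem~\ref{S3S3} do not even carry a balanced metric, since their Hopf surfaces are null-homologous. We do not know whether this weaker metric condition restricts the fundamental group.

\begin{question}
Is every finitely presented group the fundamental group of a compact balanced threefold with trivial canonical bundle?
\end{question}

\end{document}
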